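\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\bC}{\mathbf C}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\WF}{WF}

\begin{document}

\title[The inverse problem of anisotropic elastodynamics]{Uniqueness and stability for the inverse problem of anisotropic elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

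\begin{abstract}
We study the recovery of the density and the full stiffness tensor of an elastic body from the dynamic Dirichlet-to-Neumann map, in dimensions two and three, with no material symmetry. For smooth coefficients, we prove local uniqueness and H\"older stability near every homogeneous medium, and near a generic medium whose rays satisfy a \emph{no-return} assumption. Caustics and shear wave singularities are allowed. We also prove that data on any boundary patch determine the Taylor series of all the coefficients there, which gives global uniqueness for real analytic media.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The inverse problem of elastodynamics is to determine the density and the stiffness of a body from measurements of elastic waves on its surface. For a scalar wave equation, the corresponding problem is solved by the Boundary Control method \cite{BK92,Tat95}. That method relies on analyticity of the coefficients in time and on the presence of a single characteristic cone. The recent works \cite{FO26,ORS26} dispense with the first requirement under geometric assumptions. Here we address the second one, for the general equations of linear elasticity. In three dimensions these have $22$ unknown coefficients and three wave speeds, which may cross.

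Let $n\in\{2,3\}$, and let $\Omega\subset\R^n$ be bounded, open and connected, with smooth boundary. Let $\E$ be the real vector space of pairs $m=(\rho,\bC)$, where $\rho\in\R$ and $\bC_{ijkl}=\bC_{jikl}=\bC_{klij}$. Let $\E_+$ be the open cone where $\rho>0$ and $\bC e:e>0$ for all symmetric matrices $e\ne0$. A \emph{medium} on $\Ob$ is a smooth map $m\colon\Ob\to\E_+$. A medium on $\R^n$ is in addition required to have bounded derivatives and values in a compact subset of $\E_+$. The elastic wave operator is
\[
P_mu=\rho\,\partial_t^2u-\Div(\bC\nabla u),\qquad (\bC\nabla u)_{ij}=\bC_{ijkl}\partial_lu_k .
\]
For $T>0$ and $g\in C_c^\infty((0,T)\times\partial\Omega;\C^n)$, let $u$ solve $P_mu=0$ in $(0,T)\times\Omega$ with boundary value $g$ and zero initial data. The Dirichlet-to-Neumann map is
\[
\Lambda_mg=(\bC\nabla u)\nu\,|_{(0,T)\times\partial\Omega},
\]
where $\nu$ is the outward unit normal.

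Our geometric assumption is stated in terms of rays. The Christoffel matrix and the slowness set are
\[
\Gamma(x,\xi)_{ik}=\bC_{ijkl}(x)\xi_j\xi_l,\qquad \mathcal S=\{(x,\xi):\det(\Gamma(x,\xi)-\rho(x))=0\}.
\]
For $p\in\R^n$ put $H_p=\frac12\,p\cdot(\Gamma-\rho)p$. At a point of $\mathcal S$, let $\mathcal V(x,\xi)$ be the convex hull of the vectors $(\partial_\xi H_p,-\partial_xH_p)$ with $\Gamma p=\rho p$ and $\rho|p|^2=1$. A \emph{ray} is a Lipschitz curve $(x(t),\xi(t))$ in $\mathcal S$ whose derivative lies in $\mathcal V$ almost everywhere. Where the eigenvalues of $\Gamma$ have constant multiplicity, the rays are the usual bicharacteristics. By homogeneity, every ray satisfies
\begin{equation}\label{eq_euler}
\xi\cdot\dot x=1 .
\end{equation}

\begin{assumption}[No return]\label{ass}
The medium is defined on $\R^n$, and there is $T_0>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
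\item Every ray with $x(0)\in\Ob$ satisfies $x(\pm T_0)\notin\Ob$.
\item If two rays satisfy $x_1(0)=x_2(0)\in\Ob$ and $\xi_2(0)\in\R_+\xi_1(0)$, then there is no $t$ with $0<|t|\le T_0$ and $x_1(t)=x_2(-t)\in\Ob$.
\end{enumerate}
\end{assumption}

In words, rays leave the body, and two waves sent from one point in opposite directions do not collide later. Let $\mathcal G$ be the set of media on $\Ob$ having an extension that satisfies Assumption~\ref{ass}. We first state the uniqueness results that follow from our stability estimate.

\begin{theorem}\label{thm_unique}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The set $\mathcal G$ is open in $C^\infty(\Ob;\E)$. Every medium in an open and dense subset of $\mathcal G$ has a neighbourhood on which $m\mapsto\Lambda_m$ is injective, for $T$ large enough.
\item For every compact $\mathcal K\subset\E_+$ there are $k,\eps,T>0$ such that $m\mapsto\Lambda_m$ is injective on the set of all media with values in $\mathcal K$ and $\|\nabla m\|_{C^k(\Ob)}\le\eps$.
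\end{enumerate}
\end{theorem}

\subsection{The main stability result}

For $m\in\E_+$, let $d(m)$ be the largest number of distinct eigenvalues of $\Gamma(\xi)$, $\xi\in\R^n$. We measure the data by
\[
\mathcal D(m_1,m_2)=\sup|\langle(\Lambda_{m_1}-\Lambda_{m_2})g,g'\rangle|,
\]
where $g,g'\in C_c^\infty((0,T)\times\partial\Omega;\C^n)$ have $H^2$ norm at most one and the pairing is bilinear.

\begin{theorem}\label{thm_main}
Let $m_*$ satisfy Assumption~\ref{ass}. Suppose that, in a neighbourhood of $\Ob$, the medium $m_*$ is real analytic and $d(m_*(x))$ is constant. Choose $R,S$ such that $|x|<R$ and $|\xi|<S$ for all $(x,\xi)$ in the slowness set of $m_*$ with $x\in\Ob$, and let $T>2\max(T_0,SR)$. Then there are $k$ and $\eps>0$ such that
\[
\|m_1-m_2\|_{L^\infty(\Omega)}\le\mathcal D(m_1,m_2)^{1/14}
\]
for all smooth media $m_1,m_2$ on $\Ob$ with $\|m_j-m_*\|_{C^k(\Ob)}\le\eps$.
\end{theorem}

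Only the reference medium is analytic. The media $m_1,m_2$ need not agree near $\partial\Omega$, and nothing is assumed about their symmetry or the multiplicity of their characteristics. We have not optimized the exponent.

The algebraic part of the proof also gives boundary determination, with no assumption on the media.

\begin{theorem}\label{thm_boundary}
Let $m_1,m_2$ be media on $\Ob$, let $T>0$, and let $\Sigma\subset\partial\Omega$ be open and nonempty. Suppose that $\Lambda_{m_1}g=\Lambda_{m_2}g$ on $(0,T)\times\Sigma$ for all $g$ supported in this set. Then $m_1-m_2$ vanishes to infinite order on $\Sigma$. In particular, $m_1=m_2$ if both are real analytic near $\Ob$.
\end{theorem}

\begin{remark}
We do not prove global uniqueness for arbitrary smooth media. Also, unlike \cite{FO26}, we use the full Dirichlet-to-Neumann map and not a formally determined part of it.
\end{remark}

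\subsection{Examples}\label{sec_examples}

In a homogeneous medium, $\xi$ is constant along rays, so $\xi\cdot(x(t)-x(0))=t$ by \eqref{eq_euler}. Hence Assumption~\ref{ass} holds for every $\Omega$, and Theorem~\ref{thm_main} applies near every constant $m_*\in\E_+$. The medium $a(x)m_*$ has the same rays for any scalar function $a>0$.

In an isotropic medium $d=2$. If the ratio of the two wave speeds is constant, then both kinds of rays follow the geodesics of one Riemannian metric. Assumption~\ref{ass} then holds if these geodesics leave $\Ob$ for good within a bounded time and have no self-intersections in $\Ob$. Conjugate points are allowed. Theorem~\ref{thm_main} covers all small anisotropic perturbations of an analytic medium of this kind, although their two shear speeds may split and cross in an uncontrolled way.

\subsection{Previous literature}

For isotropic media, Rachele \cite{Rac00,Rac03} recovered the wave speeds and the density under geometric hypotheses, and Stefanov, Uhlmann and Vasy \cite{SUV18} recovered the speeds under a convex foliation condition. The static isotropic problem was solved for nearly constant shear modulus in \cite{NU94,ER02}, and a solution without smallness was announced in \cite{OAI26}.

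Results for anisotropic media have used additional structure. Certain parameters of transversely isotropic media are recovered from travel times in \cite{MR07,dHUV20}. De Hoop, Nakamura and Zhai \cite{dHNZ19} proved boundary determination, and uniqueness for piecewise analytic coefficients, for transversely isotropic and orthorhombic media with known axes. Tensors without symmetry are treated in \cite{dHNZ19,CNO20} when they are piecewise constant and the interfaces are curved. It is shown in \cite{dHILV23} that a generic constant tensor is determined by a piece of its slowness surface. To our knowledge, there was no uniqueness theorem for smooth tensors without symmetry, even near a constant isotropic one, and no boundary determination result for them.

Our proof draws on several known ideas. Passing from analytic to generic coefficients through a stable estimate with a compact error is the strategy of Stefanov and Uhlmann \cite{SU05}. The reflection coefficients of Section~\ref{sec_reflection} are those of linearized seismic inversion \cite{BB90,SdH02}. We analyse them with the Stroh formalism and the Riccati equation for the surface impedance \cite{Str62,FM02}. Propagation of singularities along generalized rays goes back to Ivrii \cite{Ivr79} and Wakabayashi \cite{Wak84}, and the support argument of Section~\ref{sec_linear} follows Boman and Quinto \cite{BQ87}.

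As in \cite{FO26}, the unknown is read from the leading amplitude of progressive waves. There, the wave fronts foliate the whole domain. Shear wave fronts do not, so we use progressive waves only near one point of the reference medium. This is made possible by two facts. First, reflections at nearly normal incidence detect every perturbation of every elastic medium. Second, the product of two waves crossing in opposite directions can be computed near the crossing point alone, so that no parametrix is needed.

\subsection{Plan of the paper}

Section~\ref{sec_reflection} proves the first of these facts. Section~\ref{sec_high} uses the second to estimate the high frequencies of $m_1-m_2$. Section~\ref{sec_linear} solves the linearized problem at an analytic medium, and Section~\ref{sec_proofs} proves the three theorems. The appendices contain the microlocal tools.

\section{Reflection coefficients}\label{sec_reflection}

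In this section $m=(\rho,\bC)\in\E_+$ is constant and $\eta$ is a unit vector. We call $\xi\ne0$ \emph{regular} if $\Gamma(\xi)$ has $d(m)$ distinct eigenvalues. The other vectors form a proper algebraic cone. Near a regular vector, the eigenvalues have constant multiplicity, and they and their eigenprojections are analytic.

A \emph{reflection pair} with offset $s\in\eta^\perp$ consists of regular vectors $\xi,\xi'$ and real polarizations $p,p'$ such that
\[
\xi=s+\zeta\eta,\quad \xi'=-s+\zeta'\eta,\quad \zeta,\zeta'>0,\qquad \Gamma(\xi)p=\rho p,\quad\Gamma(\xi')p'=\rho p'.
\]
It defines a linear functional of $f=(\rho_f,\bC_f)\in\E$ by
\begin{equation}\label{eq_R}
\mathsf R(f)=\bC_f(p\otimes\xi):(p'\otimes\xi')+\rho_f\,p\cdot p'.
\end{equation}

\begin{proposition}\label{prop_span}
For every $\eps>0$, the functionals \eqref{eq_R} of the reflection pairs with $|s|<\eps$ span the dual of $\E$.
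\end{proposition}

\subsection{The surface impedance}

Write $\Gamma(\xi,\xi')_{ik}=\bC_{ijkl}\xi_j\xi_l'$. For $s\in\eta^\perp$ set
\begin{gather*}
A_0=\Gamma(\eta,\eta),\qquad A_1=\Gamma(\eta,s),\qquad A_2=\Gamma(s,s),\\
N_0=A_0^{-1},\qquad N_1=A_0^{-1}A_1,\qquad N_2=A_2-A_1^TA_0^{-1}A_1 .
\end{gather*}
The real matrices $A_j,N_j$ are homogeneous polynomials of degree $j$ in $s$. The symmetry $\bC_{ijkl}=\bC_{ijlk}$ gives $A_1\eta=A_0s$ and $A_2\eta=A_1^Ts$, that is,
\begin{equation}\label{eq_rigid}
N_1\eta=s,\qquad N_2\eta=0 .
\end{equation}
The map $m\mapsto(\rho,N_0,N_1,N_2)$ and its differential are injective. Indeed, the $N_j$ determine the $A_j$ by smooth formulas, and these determine $\Gamma(\xi)$ for all $\xi$. A tensor with vanishing Christoffel matrix is antisymmetric in $(j,l)$ and symmetric in $(k,l)$, and hence is zero.

Let $z=\eta\cdot x$. For $u=e^{\kappa t+is\cdot x}U(z)$ and $W=A_0U'+iA_1U$, the equation $P_mu=0$ reads
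\begin{equation}\label{eq_stroh}
U'=N_0W-iN_1U,\qquad W'=(N_2+\kappa^2\rho)U-iN_1^TW .
\end{equation}
Let $(s,\kappa)\ne0$ be real. The system has no purely imaginary exponent, since $\Gamma(s+\zeta\eta)+\kappa^2\rho>0$ for real $\zeta$. If a solution decays as $z\to\infty$, then integration by parts gives
\[
-\overline{U(0)}\cdot W(0)=\int_0^\infty\bigl(\bC\nabla u:\overline{\nabla u}+\kappa^2\rho|U|^2\bigr)\big|_{t=0}\,dz .
\]
This is positive unless $U=0$, because a decaying rigid motion vanishes. So a decaying solution is determined by $U(0)$, and the same is true for $z\to-\infty$. Both spaces of solutions therefore have dimension $n$. Those decaying as $z\to\infty$ are given by
\[
W=-ZU,\qquad U(z)=e^{-zL}U(0),\qquad L=N_0Z+iN_1,
\]
where the \emph{impedance} $Z=Z(s,\kappa)$ is Hermitian and positive definite. It is homogeneous of degree one and satisfies $\overline{Z(s,\kappa)}=Z(-s,\kappa)$. It extends holomorphically near each real $(s,\kappa)\ne0$, as does the decaying subspace. Inserting $W=-ZU$ in \eqref{eq_stroh} gives the Riccati equation
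\begin{equation}\label{eq_riccati}
ZN_0Z+i(ZN_1-N_1^TZ)=N_2+\kappa^2\rho .
\end{equation}

The next lemma is the algebraic core of the paper.

\begin{lemma}\label{lem_algebra}
Let $\dot\rho\in\R$, and for $j=0,1,2$ let $\dot N_j$ be a real matrix, homogeneous polynomial of degree $j$ in $s$. Suppose that $\dot N_1\eta=\dot N_2\eta=0$ and
\begin{equation}\label{eq_lin_riccati}
Z\dot N_0Z+i(Z\dot N_1-\dot N_1^TZ)=\dot N_2+\kappa^2\dot\rho
\end{equation}
for all $s\in\eta^\perp$ and $\kappa>0$. Then $\dot\rho$ and all $\dot N_j$ vanish.
\end{lemma}

\begin{proof}
Put $\lambda=\dot\rho/\rho$. Comparing \eqref{eq_riccati} and \eqref{eq_lin_riccati} at $s=0$ gives $\dot N_0=\lambda N_0$. Hence $X=\dot N_1-\lambda N_1$ and $Y=\dot N_2-\lambda N_2$ satisfy
\begin{equation}\label{eq_XY}
i(ZX-X^TZ)=Y,\qquad X\eta=-\lambda s,\qquad Y\eta=0 .
\end{equation}
By continuity, this also holds for $\kappa=0$, $s\neq0$. Write $Z(s,0)\eta=a(s)+ib(s)$ with $a,b$ real. As $Z$ is Hermitian and positive, $a\cdot\eta>0$ and $b\cdot\eta=0$. Evaluating the quadratic form \eqref{eq_riccati} on $\eta$ and using \eqref{eq_rigid}, we find
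\begin{equation}\label{eq_bs}
2\,b(s)\cdot s=-\overline{Z\eta}\cdot N_0Z\eta<0\qquad(s\ne0,\ \kappa=0).
\end{equation}
The same computation in \eqref{eq_XY} gives $\lambda\,b(s)\cdot s=0$. So $\lambda=0$.

Now $X\eta=0$, and applying \eqref{eq_XY} to $\eta$ gives $X^Ta=X^Tb=0$. The vectors $a,b$ are independent, so $X(s)$ has rank at most $n-2$. If $n=2$, then $X=0$.

Let $n=3$ and suppose that $X\ne0$. The matrix $Z_0=Z(0,1)$ is real, and the terms of first order in $s$ in \eqref{eq_XY} show that $Z_0X(s)$ is symmetric. A linear space of symmetric matrices of rank at most one has dimension at most one. Thus
\[
X(s)=\alpha(s)\,c\otimes Z_0c
\]
for a linear form $\alpha\ne0$ and a fixed vector $c\neq0$. From $X\eta=0$ we get $Z_0c\cdot\eta=0$, so $c$ is not parallel to $\eta$. From $X^Tb=0$ and continuity we get $c\cdot b(s)=0$ for all $s\ne0$. If $s$ is the projection of $c$ on $\eta^\perp$, this contradicts \eqref{eq_bs}. Hence $X=0$, and then $Y=0$.
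\end{proof}

\subsection{Proof of Proposition~\ref{prop_span}}

Let a dot denote the derivative with respect to $m$ in the direction $f\in\E$. Put $L^\sharp(s,\kappa)=L(-s,\kappa)^T$, which equals $L^*$ for real arguments, and
\begin{equation}\label{eq_calR}
\mathcal R_f(s,\kappa)=L^\sharp\dot A_0L-iL^\sharp\dot A_1+i\dot A_1^TL+\dot A_2+\kappa^2\dot\rho .
\end{equation}
For real $(s,\kappa)$, and decaying solutions $u,v$ with profiles $U,V$, we have at $t=0$
\begin{equation}\label{eq_density}
\bC_f\nabla u:\overline{\nabla v}+\kappa^2\rho_f\,u\cdot\overline v=V^*\mathcal R_fU .
\end{equation}

\begin{lemma}\label{lem_calR}
If $\mathcal R_f(s,1)=0$ for all small $s\in\eta^\perp$, then $f=0$.
\end{lemma}

\begin{proof}
By analyticity and homogeneity, $\mathcal R_f=0$ for all real $s$ and $\kappa>0$. We have
\begin{gather*}
\dot N_0=-N_0\dot A_0N_0,\qquad\dot N_1=N_0(\dot A_1-\dot A_0N_1),\\
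\dot N_2=\dot A_2-\dot A_1^TN_1-N_1^T\dot A_1+N_1^T\dot A_0N_1 .
\end{gather*}
Substituting $L=N_0Z+iN_1$ in \eqref{eq_calR} therefore gives
\[
\mathcal R_f=\dot N_2+\kappa^2\dot\rho-Z\dot N_0Z-i(Z\dot N_1-\dot N_1^TZ).
\]
Differentiating \eqref{eq_rigid} gives $\dot N_1\eta=\dot N_2\eta=0$. Lemma~\ref{lem_algebra} applies, and $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_span}]
Suppose that all these functionals annihilate $f$. The non-regular points of the slowness set form a semialgebraic set of dimension at most $n-2$. So, for a dense set of small $s\in\eta^\perp$, the lines $\pm s+\R\eta$ avoid them. Fix such an $s$.

Each ordered eigenvalue of $\Gamma(s+\zeta\eta)$ is less than $\rho$ at $\zeta=0$ and tends to infinity with $\zeta$. Hence there are $n$ independent solutions $e^{t-\xi\cdot x}p$ with $\xi=s+\zeta\eta$ and $\zeta>0$. They are decaying solutions of \eqref{eq_stroh} for the parameters $(is,1)$. Thus the vectors $p$ form a basis, and $L(is,1)p=\zeta p$. Likewise the vectors $p'$ form a basis, and $L(-is,1)p'=\zeta'p'$. By \eqref{eq_calR},
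\[
p'\cdot\mathcal R_f(is,1)p=\mathsf R(f)=0 .
\]
So $\mathcal R_f(is,1)=0$ for all small real $s$. Being holomorphic, $\mathcal R_f(\cdot,1)$ vanishes near the origin, and Lemma~\ref{lem_calR} gives $f=0$.
\end{proof}

\section{The high frequency estimate}\label{sec_high}

\subsection{Setup}

For $f=(\rho_f,\bC_f)$ define the bilinear expression
\[
Q_f(u,v)=\bC_f\nabla u:\nabla v-\rho_f\,\partial_tu\cdot\partial_tv .
\]
Let $P_{m_1}u=P_{m_2}v=0$ in $(0,T)\times\Omega$, with boundary values $g,g'\in C_c^\infty$, and with $u=0$ near $t=0$ and $v=0$ near $t=T$. Integration by parts gives
\begin{equation}\label{eq_identity}
\int_0^T\!\!\int_\Omega Q_{m_1-m_2}(u,v)\,dx\,dt=\langle(\Lambda_{m_1}-\Lambda_{m_2})g,g'\rangle .
\end{equation}

Fix a radial $\psi_0\in C_c^\infty(\{|\eta|<2\})$ equal to one for $|\eta|\le1$, and put $\psi(\eta)=\psi_0(\eta)-\psi_0(2\eta)$. In this section $m_*$ is any smooth medium satisfying Assumption~\ref{ass}, and $T>2T_0$.

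\begin{proposition}\label{prop_high}
There is $\eps_1>0$ with the following property. Let $m_1,m_2$ be media on $\R^n$ with $\|m_j-m_*\|_{C^1}\le\eps_1$, and let $f=1_\Omega(m_1-m_2)$. Then
\[
\|\psi(hD)f\|_{L^\infty}\le Ch^{1/4}\|f\|_{L^\infty}+Ch^{-6}\,\mathcal D(m_1,m_2),\qquad 0<h\le1 .
\]
The constant is uniform for $m_1,m_2$ in a bounded subset of $C_b^\infty(\R^n)$.
\end{proposition}

All constants in this section are uniform in the same sense.

\subsection{Preliminary lemmas}

We first note that the no-return assumption is stable.

\begin{lemma}\label{lem_open}
There is $\eps_0\in(0,T_0)$ with the following property. For $j=1,2$, let $\|m_j-m_*\|_{C^1}\le\eps_0$ and let $(x_j,\xi_j)$ be a ray of $m_j$. Suppose that $x_1(0)=x_2(0)$ is within distance $\eps_0$ of $\Ob$, and that the angle between $\xi_1(0)$ and $\xi_2(0)$ is at most $\eps_0$. Then
\begin{enumerate}[label=(\alph*)]
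\item $x_j(t)\notin\Ob$ for $T_0-\eps_0\le|t|\le T_0$;
\item there is no $t$ with $0<|t|\le T_0$ and $x_1(t)=x_2(-t)\in\Ob$.
\end{enumerate}
If instead the rays belong to two constant media within $\eps_0$ of the range of $m_*$, then $x_1(t)\ne x_2(-t)$ for all $t\ne0$.
\end{lemma}

\begin{proof}
Rays are uniformly Lipschitz, and $|\xi|$ is bounded above and below on them. By \eqref{eq_euler}, if the angle is small, then $\xi_1(0)\cdot\dot x_j(t)\ge c>0$ for $j=1,2$ and $|t|\le t_1$, with a uniform $t_1>0$. So $x_1(t)\ne x_2(-t)$ for $0<|t|\le t_1$. In constant media this holds for all $t\neq0$, as $\xi_j$ is constant.

The set $\mathcal V$ is convex and depends upper semicontinuously on the point and on the medium in $C^1$. Hence a uniform limit of rays of converging media is a ray of the limit medium. If (a) or (b) failed for a sequence $\eps_0\to0$, the Arzel\`a--Ascoli theorem would give rays of $m_*$ violating Assumption~\ref{ass}.
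\end{proof}

We construct waves in rescaled variables $(\tau,y)$. A \emph{source} is a Schwartz function
\[
F(\tau,y)=\int e^{i(y\cdot\xi-\omega\tau)}\widehat F(\omega,\xi)\,d\omega\,d\xi,\qquad\widehat F\in C_c^\infty(\{\omega>0,\ \xi\ne0\};\C^n).
\]
Two sources $F,F'$ form an \emph{admissible pair} if the angle between $\xi$ and $\xi'$ is at most $\eps_0$ whenever $(\omega,\xi)\in\supp\widehat F$ and $(\omega',\xi')\in\supp\widehat{F'}$.

Let $E_\mu^\pm$ be the retarded and advanced solution operators of $P_\mu$ on $\R^{1+n}$. Let $c_0$ bound the speed of propagation of all media under consideration. The energy estimate, Korn's inequality and finite speed of propagation give
\begin{equation}\label{eq_energy}
\|\langle y\rangle^N\partial^\alpha E^\pm_\mu F(\tau)\|_{L^2}\le C_{N,\alpha}\langle\tau\rangle^N .
\end{equation}
They also show that $E_\mu^\pm F$ and its derivatives decrease rapidly in $(\tau,y)$ outside the cone $|y|\le\pm2c_0\tau$. For higher derivatives we use time derivatives and elliptic regularity. For $\alpha=0$ we use that $F$ is the time derivative of a source.

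Given an admissible pair and two media $\mu_1,\mu_2$, set
\begin{equation}\label{eq_uv}
u=(E^+_{\mu_1}-E^-_{\mu_1})F,\qquad v(\tau,y)=\bigl((E^+_{\mu_2}-E^-_{\mu_2})F'\bigr)(-\tau,y).
\end{equation}
Then $P_{\mu_1}u=P_{\mu_2}v=0$. The next lemma shows that these waves interact only near the origin. We write $\partial=\nabla_{\tau,y}$ and $T_1=T_0-\eps_0$.

\begin{lemma}\label{lem_separation}
Let $\|m_j-m_*\|_{C^1}\le\eps_0$, $\dist(x,\Ob)\le\eps_0$ and $0<h\le1$. Put $\mu_j(y)=m_j(x+hy)$ and $\Omega_{x,h}=(\Omega-x)/h$. Then, for every $N$,
\begin{align}
\int_{\Omega_{x,h}}|\partial u||\partial v|\,dy&\le C_N\langle\tau\rangle^{-N}&&\text{for }h|\tau|\le T_0,\label{eq_sep}\\
\|(u,\partial u,v,\partial v)(\tau)\|_{L^2(\Omega_{x,h})}&\le C_Nh^N&&\text{for }T_1\le h|\tau|\le T_0.\label{eq_exit}
\end{align}
If $\mu_1,\mu_2$ are constant media within $\eps_0$ of the range of $m_*$, then \eqref{eq_sep} holds for all $\tau$, with the integral taken over $\R^n$.
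\end{lemma}

\begin{proof}
Suppose that the left side of \eqref{eq_sep}, multiplied by $\langle\tau\rangle^N$, tends to infinity along a sequence of parameters. By \eqref{eq_energy}, $\hbar=1/|\tau|\to0$. After passing to a subsequence, $x$ converges, $h|\tau|\to r\in[0,T_0]$, the media $m_j$ converge in $C^\infty_{\rm loc}$, and $\tau$ has a fixed sign, say positive.

The function $w(t,X)=(E^+_{\mu_1}F)(t/\hbar,X/\hbar)$ solves $\hbar^2Pw=F(t/\hbar,X/\hbar)$ in the medium $m_1(x+h\tau X)$. The right side has semiclassical wave front set $\{(0,0)\}\times\supp\widehat F$. On $\WF(w)$ we have $t\ge0$. Also, $\omega$ stays in a compact subset of $(0,\infty)$, since $E^+_{\mu_1}$ commutes with time translations. By ellipticity, $\xi$ is then bounded on $\WF(w)$, so there are no points at fibre infinity.

By Lemma~\ref{lem_propagation}, every point of $\WF(w)$ is joined to $\{(0,0)\}\times\supp\widehat F$ by a backward ray of the limit medium. Indeed, a ray avoiding this set could be continued inside $\WF(w)$ into $t<0$. The same argument applies to advanced solutions.

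Thus, at $t=1$, the rescaled wave $u$ and its derivatives are $O(\hbar^\infty)$ away from the compact set of endpoints $X_1(1)$ of these rays. The rescaled wave $v$ is $O(\hbar^\infty)$ away from the corresponding set of endpoints $X_2(-1)$. For large $|X|$ we use here the decay noted after \eqref{eq_energy}. By Lemma~\ref{lem_open}, the two sets are disjoint if $r=0$, and they do not meet in $(\Ob-x)/r$ if $r>0$. So the integral in \eqref{eq_sep} is $O(\hbar^\infty)$, a contradiction.

The same proof gives the assertion for constant media. With Lemma~\ref{lem_open}(a), it also gives \eqref{eq_exit}.
\end{proof}

For constant media $\mu_1,\mu_2$ and an admissible pair, define a function $\Phi$ with values in the complexified dual of $\E$ by
\[
\Phi(y)f=\int_\R Q_f(u,v)(\tau,y)\,d\tau .
\]
By Lemma~\ref{lem_separation}, \eqref{eq_energy} and the Cauchy--Schwarz inequality, $\langle y\rangle^N\Phi$ is bounded in $L^1$ for every $N$. The energy estimate and dominated convergence in $\tau$ show that $\Phi\in L^1$ depends continuously on $(\mu_1,\mu_2)$.

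\begin{lemma}\label{lem_reproduce}
There are $\eps_1\in(0,\eps_0]$ and finitely many admissible pairs with the following property. Let $\dist(x_0,\Ob)\le\eps_0$, let $\mu_1,\mu_2$ be constant media within $\eps_1$ of $m_*(x_0)$, and let $\Phi_1,\dots,\Phi_J$ be the associated functions. Then there are $\beta_1,\dots,\beta_J$ in a fixed bounded set of Schwartz functions $\R^n\to\E\otimes\C$ such that
\begin{equation}\label{eq_reproduce}
\psi(hD)f(x_0)=\sum_{l=1}^J\int\beta_l(y')\int\Phi_l(y)f(x_0+hy'+hy)\,dy\,dy'
\end{equation}
for all $h>0$ and $f\in L^\infty(\R^n;\E)$.
\end{lemma}

\begin{proof}
First take $\mu_1=\mu_2=m_*(x_0)$, a vector $\eta\ne0$, and $0\ne f\in\E\otimes\C$. Proposition~\ref{prop_span}, in the direction $\eta/|\eta|$, gives a reflection pair with arbitrarily small offset and $\mathsf R(f)\neq0$. Choose $\omega_0>0$ with $\omega_0(\xi+\xi')=\eta$. Near $\omega_0\xi$ and $\omega_0\xi'$ we have smooth dispersion relations $\omega(q)$ and $\omega'(q)$, equal to $\omega_0$ at these points, with smooth eigenprojections $\Pi,\Pi'$.

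Take $\widehat F=\chi p$ and $\widehat{F'}=\chi'p'$, where $\chi,\chi'\ge0$ are narrow bumps at $(\omega_0,\omega_0\xi)$ and $(\omega_0,\omega_0\xi')$. This pair is admissible. Up to a nonzero constant,
\[
u=\int e^{i(y\cdot q-\omega(q)\tau)}a(q)\Pi(q)p\,dq,\qquad a(q)=\chi(\omega(q),q)/\omega(q),
\]
and there is a similar formula for $v$. Therefore, with $c\ne0$,
\[
\widehat\Phi(\eta)f=c\int\delta\bigl(\omega(q)-\omega'(\eta-q)\bigr)\,a(q)a'(\eta-q)\bigl(\mathsf R(f)+o(1)\bigr)\,dq,
\]
where $o(1)$ tends to zero as the bumps shrink. The delta function defines a positive surface measure, because $\eta\cdot(\nabla\omega+\nabla\omega')>0$ for small offsets by \eqref{eq_euler}. So $\widehat\Phi(\eta)f\ne0$ for narrow bumps.

By continuity and compactness in $(x_0,\eta,f/|f|)$, there are finitely many pairs and $\eps_1>0$ such that $\sigma=(\widehat\Phi_1,\dots,\widehat\Phi_J)$ satisfies $|\sigma(\eta)f|\ge c|f|$ for $1/2\le|\eta|\le2$ and for all media in the statement. The derivatives of $\sigma$ are uniformly bounded. Let $\widehat\beta_l$ be the columns of $\psi\,(\sigma^*\sigma)^{-1}\sigma^*$. Then $\sum_l\beta_l*\Phi_l=\check\psi\,\mathrm{Id}$, which is \eqref{eq_reproduce}.
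\end{proof}

\subsection{Proof of the high frequency estimate}

\begin{proof}[Proof of Proposition~\ref{prop_high}]
Write $\|f\|=\|f\|_{L^\infty}$ and $\mathcal D=\mathcal D(m_1,m_2)$. We estimate $\psi(hD)f(x_0)$. We may assume that $h^{1/2}\le\eps_0/2$ and $\dist(x_0,\Ob)\le\eps_0/2$, since otherwise the bound is trivial. Fix one of the pairs in Lemma~\ref{lem_reproduce}. Let $|x-x_0|\le h^{1/2}$, and let $u,v$ be as in Lemma~\ref{lem_separation}.

\medskip\noindent
\textbf{1. Using the data.}
Translate the measurement interval to $(-T/2,T/2)$. Let $\vartheta\in C_c^\infty(-T_0,T_0)$ equal one on $[-T_1,T_1]$. Put
\[
u^h(t,X)=\vartheta(t)\,u(t/h,(X-x)/h),
\]
and define $v^h$ in the same way. By \eqref{eq_energy}, their boundary values are $O(h^{-2})$ in $H^2$. By \eqref{eq_exit}, $P_{m_1}u^h$ and $P_{m_2}v^h$ are $O(h^\infty)$ in $L^2(\R\times\Omega)$. So $u^h$ and $v^h$ differ by $O(h^\infty)$ in $H^1$ from the forward and backward solutions with the same boundary values. We apply \eqref{eq_identity} to those solutions. The change of variables to $(\tau,y)$ produces a factor $h^{n-1}$, and $n\le3$. Using \eqref{eq_exit} again, we obtain
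\begin{equation}\label{eq_step1}
\Bigl|\int_{h|\tau|\le T_1}\int Q_{f(x+hy)}(u,v)\,dy\,d\tau\Bigr|\le Ch\|f\|+Ch^{-6}\mathcal D .
\end{equation}

\medskip\noindent
\textbf{2. Freezing the coefficients.}
Let $u^0,v^0$ be the waves \eqref{eq_uv} for the constant media $m_1(x_0),m_2(x_0)$, and let $\Phi$ be the associated function. We have
\[
|\mu_j(y)-m_j(x_0)|+|\nabla\mu_j(y)|\le Ch^{1/2}\langle y\rangle .
\]
Apply the energy estimate to the retarded and advanced parts separately. With \eqref{eq_energy} and the decay noted after it, this gives
\[
\|\partial(u-u^0)(\tau)\|_{L^2}+\|\partial(v-v^0)(\tau)\|_{L^2}\le Ch^{1/2}\langle\tau\rangle^2 .
\]
Combining this with Lemma~\ref{lem_separation}, we find for $h|\tau|\le T_1$
\begin{align*}
\int\bigl|Q_{f(x+hy)}(u,v)-Q_{f(x+hy)}(u^0,v^0)\bigr|\,dy
&\le C\|f\|\min\bigl(h^{1/2}\langle\tau\rangle^2,\langle\tau\rangle^{-6}\bigr)\\
&\le C\|f\|\,h^{1/4}\langle\tau\rangle^{-2}.
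\end{align*}
The times $h|\tau|>T_1$ contribute $O(h^\infty)$ to $\Phi$ in $L^1$. Hence \eqref{eq_step1} yields
\begin{equation}\label{eq_step2}
\Bigl|\int\Phi(y)f(x+hy)\,dy\Bigr|\le Ch^{1/4}\|f\|+Ch^{-6}\mathcal D .
\end{equation}

\medskip\noindent
\textbf{3. Conclusion.}
In \eqref{eq_reproduce}, use \eqref{eq_step2} with $x=x_0+hy'$ when $|y'|\le h^{-1/2}$. The remaining $y'$ contribute $O(h^\infty)\|f\|$, because the $\beta_l$ decrease rapidly.
\end{proof}

\section{The linearized problem at an analytic medium}\label{sec_linear}

In this section $m_*$ and $T$ are as in Theorem~\ref{thm_main}. We write $P=P_{m_*}$ and $E^\pm=E^\pm_{m_*}$.

\begin{proposition}\label{prop_linear}
Let $f\colon\R^n\to\E$ be continuous and supported in $\Ob$. Suppose that $\iint Q_f(u,v)\,dx\,dt=0$ for all $u,v$ as in \eqref{eq_identity} with $m_1=m_2=m_*$. Then $f=0$.
\end{proposition}

\subsection{Local progressive waves}

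We need exact solutions that vanish ahead of a front, also for the slow modes. They exist locally because the progressive wave expansion converges for analytic coefficients \cite{Lud60}. We include the short proof. Put the origin at a point of $\Ob$, let $\eta$ be a unit vector, and write $z=\eta\cdot x$.

\begin{lemma}\label{lem_progressive}
Let $\xi=s+\zeta\eta$ be regular for $m_*(0)$, with $\zeta>0$ and $s\in\eta^\perp$ small, and let $\Gamma(0,\xi)p=\rho(0)p$, $p\neq0$. For $\theta\in\eta^\perp$ near $s$ and $(t,x)$ near $(0,0)$, there is a solution of $Pu_0=0$ of the form
\[
u_0=\tfrac16\,(t-\varphi(x,\theta))_+^3\,b(t,x,\theta).
\]
Here $\varphi$ and $b$ are real analytic, $\varphi=\theta\cdot x$ on $\{z=0\}$, $\nabla\varphi(0,s)=\xi$, and $b(0,0,s)=p$.
\end{lemma}

\begin{proof}
Since $d(m_*(x))$ is constant, the eigenvalues of $\Gamma/\rho$ have constant multiplicity near $(0,\xi)$. Let $\omega^2$ be the one that equals $1$ at this point. By \eqref{eq_euler}, $\eta\cdot\partial_\xi\omega>0$ there. So the eikonal equation $\omega(x,\nabla\varphi)=1$ has an analytic solution with the stated data. We look for
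\[
u_0=\sum_{j\ge0}a_j(x,\theta)\frac{(t-\varphi)_+^{j+3}}{(j+3)!}.
\]
The equation becomes $M_0a_j+M_1a_{j-1}+M_2a_{j-2}=0$, where $M_0=\rho-\Gamma(x,\nabla\varphi)$ and $M_l$ is a differential operator of order $l$ in $x$. Let $\Pi$ be the orthogonal projection on $\ker M_0$. The recursion is equivalent to
\[
M_0(1-\Pi)a_j=-(1-\Pi)(M_1a_{j-1}+M_2a_{j-2}),\qquad \Pi M_1a_j=-\Pi M_2a_{j-1}.
\]
By constant multiplicity, $\Pi M_1\Pi$ has scalar principal part $2\rho\,\partial_\xi\omega\cdot\nabla$. So the second equation is an ODE for $\Pi a_j$ along the rays. On $\{z=0\}$ we prescribe $a_0=\Pi p$, and $\Pi a_j=0$ for $j\ge1$.

Choose analytic coordinates $(x_1,x')$ in which $\partial_\xi\omega\cdot\nabla=\partial_1$ and $\{z=0\}=\{x_1=0\}$. Work on the complex domain where $\ell=\delta-|x_1|-|x'|>0$, with $\delta$ small and $\theta$ complex and close to $s$. By Cauchy's estimate, a derivative turns a bound $\ell^{-j}$ into $C(j+1)\ell^{-j-1}$. Integration from $x_1=0$ turns $\ell^{-j-1}$ into $\ell^{-j}/j$ for $j\geq1$. Induction gives $|a_j|\le K^{j+1}j!\,\ell^{-j}$ for a large $K$, so the series converges for small $|t-\varphi|$.
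\end{proof}

\subsection{Proof of Proposition~\ref{prop_linear}}

Suppose that $f\ne0$. Let $B=\{|x|\le r\}$ be the smallest such ball containing $\supp f$, in the coordinates of Theorem~\ref{thm_main}. Then $0<r<R$.

\medskip\noindent
\textbf{1. Moving the sources up to $B$.}
By hypothesis,
\begin{equation}\label{eq_orth}
\iint Q_f(E^+F,E^-F')\,dx\,dt=0
\end{equation}
for $F,F'\in C_c^\infty((0,T)\times(\R^n\setminus\Ob))$. Indeed, the boundary values of each wave can be cut off at times when the other vanishes. We claim that \eqref{eq_orth} holds for all $F,F'\in L^2$ with compact support in $(SR,T-SR)\times(\R^n\setminus B)$.

Fix $F$ of the first kind. As a functional of $F'$, the left side of \eqref{eq_orth} is a distribution $w$. It vanishes for $t<0$, it vanishes outside $\Ob$ for $t<T$, and $Pw=0$ outside $B$. For $\delta>0$ consider
\[
\phi(t,x)=t+S(R-|x|)+\frac{\delta}{|x|-r}\qquad\text{on }\supp w\cap\{t<T,\ |x|>r\}.
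\]
If $\phi$ takes a value less than $T$, then it attains its minimum, at a point with $x\in\Ob$. There $|\nabla_x\phi|>S$, so $d\phi$ is non-characteristic. This contradicts Holmgren's theorem. Letting $\delta\to0$, we get $w=0$ for $t<T-SR$, $|x|>r$.

Now fix a smooth $F'$ supported in $(0,T-SR)\times(\R^n\setminus B)$, and repeat the argument in the variable $F$, with time reversed. This proves the claim for smooth sources, and the energy estimate extends it to $L^2$.

\medskip\noindent
\textbf{2. Localizing at one point.}
Move the spatial origin to a point of $\partial B\cap\supp f$, and the time origin to $T/2$. Let $\eta$ be the inward normal of $B$ there, so that
\begin{equation}\label{eq_ball}
\supp f\subset B=\{z\ge|x|^2/2r\}.
\end{equation}
Take a reflection pair for $m_*(0)$ and $\eta$, with $p,p'\ne0$ and with a small offset, $|s|<1/c_0$. Let $u_0$ and $\varphi(x,\theta)$ be given by Lemma~\ref{lem_progressive} for $(\xi,p)$. Let $u_0'$ and $\varphi'(x)$ be given by it for $(\xi',p')$, with the parameter fixed at $-s$. Choose $0<c<\min(\zeta,\zeta')$ with $|s|+c<1/c_0$.

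Let $\chi(t,x)$ be a cut-off with small support, equal to one near the origin. Let $\lambda_\delta(z)$ be smooth, zero for $z\le-\delta$ and one for $z\ge-\delta/2$. Since $\varphi=\theta\cdot x+z(\zeta+o(1))$, the function $\lambda_\delta u_0$ is supported, on $\supp\chi$, in the half-space
\[
\mathcal H=\{t\ge\theta\cdot x+cz-C\delta\}.
\]
We have
\[
P(\chi\lambda_\delta u_0)=F+[P,\chi]\lambda_\delta u_0,\qquad F=\chi\,[P,\lambda_\delta]u_0 .
\]
The source $F$ is supported in $\{z\le-\delta/2\}$, so it is allowed in Step~1. By finite speed of propagation, $u=E^+F$ is supported in $\mathcal H$.

The backward cone $\{|x|\le-c_0t\}$ meets $\{t\ge s\cdot x+cz\}$ only at the origin, near which $[P,\chi]=0$. Hence there is a neighbourhood $\mathcal N$ of the origin on which $E^+[P,\chi]\lambda_\delta u_0=0$, for all small $\delta$ and $|\theta-s|$. So $u=u_0$ in $\mathcal N\cap\{z\ge0\}$.

Construct $u'$ from $u_0'$ in the same way, and put $v(t,x)=u'(t_0-t,x)$. Then \eqref{eq_orth} applies to $u$ and $v$ for small $t_0$. On $\supp u\cap\supp v$,
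\[
\theta\cdot x+cz-C\delta\le t\le t_0+s\cdot x-cz+C\delta .
\]
By \eqref{eq_ball}, the part of this set over $B$ shrinks to the origin as $\delta$, $t_0$ and $\theta-s$ tend to zero. We may therefore replace $u,u'$ by $u_0,u_0'$ in \eqref{eq_orth}. Integrating in $t$ from $\varphi$ to $t_0-\varphi'$ gives
\begin{equation}\label{eq_radon}
\int_O\bigl(t_0-\Psi(x,\theta)\bigr)_+^5\,a(t_0,\theta,x)f(x)\,dx=0,\qquad\Psi=\varphi+\varphi',
\end{equation}
for $(t_0,\theta)$ near $(0,s)$. Here $O$ is a neighbourhood of the origin, and $a$ is analytic with values in the dual of $\E$. The leading terms of $u_0$ and $u_0'$ give $a(0,s,0)=\mathsf R/120$.

\medskip\noindent
\textbf{3. Conclusion.}
On $\{z=0\}$ we have $\Psi=(\theta-s)\cdot x$, and $\nabla_x\Psi(0,s)=(\zeta+\zeta')\eta$. So the vectors $\nabla_x\Psi$ and $\partial_{\theta_j}\nabla_x\Psi$ form a basis at $(0,s)$. The hypersurface $\Psi(\cdot,s)=0$ is the plane $z=0$, which meets $\supp f$ only at the origin. By Proposition~\ref{prop_span}, we can choose finitely many reflection pairs whose functionals $\mathsf R$ form a basis of the dual of $\E$. Lemma~\ref{lem_support}, applied to the corresponding identities \eqref{eq_radon}, gives $0\notin\supp f$. This is a contradiction. \qed

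\section{Proofs of the main results}\label{sec_proofs}

Fix a continuous linear extension operator $\mathsf E\colon C^\infty(\Ob)\to C_b^\infty(\R^n)$. A medium $m$ on $\Ob$ close to a medium $m_*$ on $\R^n$ will be extended as $m_*+\mathsf E(m-m_*)$.

\subsection{Proof of Theorem~\ref{thm_main}}

If no $k$ and $\eps$ work, there are media $m_{1,i},m_{2,i}\to m_*$ in $C^\infty(\Ob)$ with
\[
\mathcal D(m_{1,i},m_{2,i})<\delta_i^{14},\qquad\delta_i=\|m_{1,i}-m_{2,i}\|_{L^\infty(\Omega)}\to0 .
\]
Their extensions converge to $m_*$ in $C_b^\infty(\R^n)$. Put $f_i=1_\Omega(m_{1,i}-m_{2,i})/\delta_i$. For large $i$, Proposition~\ref{prop_high} gives
\[
\|\psi(hD)f_i\|_{L^\infty}\le Ch^{1/4}+Ch^{-6}\delta_i^{13}\le Ch^{1/4}\qquad\text{for }\delta_i^2\le h\le1 .
\]
Let $h_i\in[\delta_i^2,2\delta_i^2)$ be a power of two, and let $g_i=\psi_0(h_iD)f_i$. Summing over dyadic $h$ shows that $g_i$ is bounded in $C^{1/4}(\R^n)$. So a subsequence converges locally uniformly to a continuous function $f$. Since $h_i\to0$, we also have $f_i\to f$ weak-$*$ in $L^\infty$, and $\supp f\subset\Ob$.

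We check that $f\ne0$. Choose a point of $\Ob$ where $|m_{1,i}-m_{2,i}|=\delta_i$. Within distance $\delta_i$ of it there is a point $x_i$ with $B(x_i,\delta_i/2)\subset\Omega$. As $\|\nabla f_i\|_{L^\infty(\Omega)}=o(1/\delta_i)$, the function $f_i$ differs on this ball by $o(1)$ from a constant of norm one. Since $h_i/\delta_i\to0$, we get $|g_i(x_i)|\to1$. Hence $f\ne0$.

Finally, fix $g,g'$ and divide \eqref{eq_identity} by $\delta_i$. The right side tends to zero. By the energy estimate, the two solutions converge in $H^1$ to those of $m_*$. Thus $f$ satisfies the hypothesis of Proposition~\ref{prop_linear}, and $f=0$. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm_boundary}}

Let $x_0\in\Sigma$, and let $\eta$ be the inward normal there. Flatten the boundary by a change of variables whose differential at $x_0$ is the identity, keeping the Cartesian components of $u$. Then dilate space and time by $1/h$ around $(0,x_0)$. We obtain systems on large subsets of the half-space $\{z>0\}$, whose coefficients converge in $C^\infty_{\rm loc}$ to $m_j(x_0)$ as $h\to0$.

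Fix boundary data in $C_c^\infty((0,\infty)\times\eta^\perp)$ in the new variables. For small $h$ they are supported in $(0,T)\times\Sigma$. By finite speed of propagation and the energy estimate, the solutions converge in $H^1$, on bounded time intervals, to those of the homogeneous half-spaces.

It follows that the two homogeneous half-spaces have the same Dirichlet-to-Neumann map. After a Laplace transform in time and a Fourier transform in $\eta^\perp$, this map is multiplication by $Z(s,\kappa)$. So $m_1(x_0)$ and $m_2(x_0)$ have the same impedance. Subtract their Riccati equations \eqref{eq_riccati}. By \eqref{eq_rigid}, the differences of $\rho,N_0,N_1,N_2$ satisfy the hypotheses of Lemma~\ref{lem_algebra}. Hence $m_1=m_2$ on $\Sigma$.

Suppose next that $f=m_1-m_2$ vanishes to order $k\ge1$ on $\Sigma$. In the new variables, $h^{-k}f$ converges locally uniformly to $z^kf_k$, where $f_k=\partial_\eta^kf(x_0)/k!$. Passing to the limit in \eqref{eq_identity}, we get
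\[
\iint z^k\,Q_{f_k}\bigl(u,u'(t_0-\cdot)\bigr)\,dy\,d\tau=0,\qquad t_0>0,
\]
for all forward solutions $u,u'$ in the homogeneous half-space with such boundary data. Multiply by $e^{-t_0}$ and integrate in $t_0$. By Plancherel's formula and \eqref{eq_density}, and since the data are arbitrary,
\[
\int_0^\infty z^k\,e^{-zL^*}\,\mathcal R_{f_k}(s,1)\,e^{-zL}\,dz=0\qquad\text{for all }s\in\eta^\perp .
\]
The eigenvalues of $L$ have positive real part, so the map $\mathcal L\colon X\mapsto L^*X+XL$ is invertible. The integral equals $k!\,\mathcal L^{-k-1}\mathcal R_{f_k}$. Thus $\mathcal R_{f_k}=0$, and $f_k=0$ by Lemma~\ref{lem_calR}. As $x_0\in\Sigma$ was arbitrary, the theorem follows by induction. \qed

\subsection{Proof of Theorem~\ref{thm_unique}}

(a) The set $\mathcal G$ is open by Lemma~\ref{lem_open}. By Theorem~\ref{thm_main}, it suffices to show that polynomial media with $d(m(x))=n$ for all $x$ are dense in $\mathcal G$. Polynomials are dense in $C^\infty(\Ob)$.

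Symmetric matrices with a multiple eigenvalue form an algebraic set of codimension two, invariant under adding multiples of the identity. The only relation between $\Gamma(e_1)$ and $\Gamma(e_2)$ is $\Gamma(e_1)_{22}=\Gamma(e_2)_{11}$, so their traceless parts can be prescribed independently. Hence the set $\mathcal B\subset\E$ where both have a multiple eigenvalue has codimension $4>n$. For a polynomial $m$, the set $\{b-m(x):b\in\mathcal B,\ x\in\R^n\}$ therefore has measure zero. Adding to $m$ a small constant outside this set gives the required medium.

(b) By Section~\ref{sec_examples}, Theorem~\ref{thm_main} applies at every constant $m_*\in\mathcal K$, with some radius $\eps(m_*)$. Cover $\mathcal K$ by finitely many balls $B(m_*,\eps(m_*)/2)$, and take the largest of the corresponding $k$ and $T$. If $\Lambda_{m_1}=\Lambda_{m_2}$, then $m_1=m_2$ at a boundary point by Theorem~\ref{thm_boundary}. If also $\|\nabla m_j\|_{C^k}$ is small enough, both media lie in the neighbourhood of the same $m_*$, and so they coincide. \qed

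\appendix

\section{Propagation along rays}

We use the semiclassical calculus of \cite[Appendix E]{DZ19}, and write covectors as $\xi\,dx-\omega\,dt$. The following version of the theorem of \cite{Ivr79,Wak84} allows the medium to vary with $\hbar$.

\begin{lemma}\label{lem_propagation}
Let $\hbar\to0$ along a sequence, let $m_\hbar\to m$ in $C^\infty_{\rm loc}(\R^n;\E_+)$, and let $w=w_\hbar$ be polynomially bounded in $L^2_{\rm loc}$. Let $W$ be the set of finite points of $\WF(w)\setminus\WF(\hbar^2P_{m_\hbar}w)$ with $\omega>0$. Then every point of $W$ is an interior point of a curve $t\mapsto(t,x(t),\omega,\omega\xi(t))$ in $W$, where $(x,\xi)$ is a ray of $m$.
\end{lemma}

\begin{proof}
The operator $\hbar^2P_{m_\hbar}$ is symmetric. Its principal symbol $\mathsf p_\hbar$ converges to $\mathsf p=\Gamma-\rho\omega^2$, and $\det\mathsf p=0$ on $W$ by ellipticity. Suppose that a smooth real function $\phi$ has a strict local maximum $0$ on $W$ at a point $q$. We claim that the form $\{\mathsf p,\phi\}(q)$ is not definite on $\ker\mathsf p(q)$.

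Otherwise $\pm\{\mathsf p_\hbar,\phi\}+K\mathsf p_\hbar^2\ge c>0$ on a small ball $U$ around $q$, for one choice of sign, large $K$ and small $\hbar$. Take $\beta\in C_c^\infty(U)$ equal to one on an open neighbourhood $U_0$ of $q$. Take $\delta>0$ with $\phi<-\delta$ on $W\cap\overline U\setminus U_0$. Let $\chi(r)=e^{-1/r}1_{r>0}$, and for $0<\delta'<\delta$ put
\[
a=\beta\,\chi(\phi+\delta'),\qquad b=\beta\,(\chi\chi')^{1/2}(\phi+\delta').
\]
Modulo terms supported away from $\WF(w)$,
\[
\pm\{\mathsf p_\hbar,a^2\}+2Kb^2\mathsf p_\hbar^2=2b^2\bigl(\pm\{\mathsf p_\hbar,\phi\}+K\mathsf p_\hbar^2\bigr).
\]
Since $\hbar^2P_{m_\hbar}w=O(\hbar^\infty)$ microlocally in $U$, commuting with $\operatorname{Op}(a)^*\operatorname{Op}(a)$ gives
\[
\|\operatorname{Op}(b)w\|^2\le C\hbar\|Bw\|^2+O(\hbar^\infty),
\]
with $B$ microsupported in $U'=U\cap\{\phi>-\delta\}$. So a bound $w=O(\hbar^N)$ microlocally in $U'$ improves to $O(\hbar^{N+1/2})$. Iterating gives $q\notin\WF(w)$, which proves the claim.

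Consequently, for each such $\phi$ there is a real $p\in\ker\mathsf p(q)\setminus0$ with $p\cdot\{\mathsf p,\phi\}p=0$. In the coordinates $(t,\omega,x,\xi/\omega)$, this says that every proximal normal of $W$ annihilates some vector of $\mathcal F=\{(1,0)\}\times\mathcal V$. We use the weak invariance theorem \cite[Chapter 4, Section 2]{CLSW98}. Let $\mathcal F$ be upper semicontinuous with nonempty compact convex values, and let $W$ be locally closed. If $\min_{v\in\mathcal F(q)}\mathsf n\cdot v\le0$ for every proximal normal $\mathsf n$ at every $q\in W$, then from each point of $W$ there issues a solution of $\dot q\in\mathcal F(q)$ in $W$. Applying this to $\mathcal F$ and $-\mathcal F$ proves the lemma.
\end{proof}

\section{Facts from analytic microlocal analysis}

A distribution defines the zero microfunction at a point of $T^*\R^n\setminus0$ exactly when that point is outside its analytic wave front set $\WF_A$. We use three classical results.

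\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item If a smooth real function $\phi$ has a local minimum on $\supp f$ at $x_0$, and $d\phi(x_0)\ne0$, then $(x_0,\pm d\phi(x_0))\in\WF_A(f)$ \cite[Theorem 8.5.6]{Hor90}.
\item A square matrix of microdifferential (analytic pseudodifferential) operators whose principal symbol is invertible at a point is invertible on germs of microfunctions there \cite[Chapter II]{SKK73}. Together with (B1), this contains Holmgren's theorem for systems.
\item Let $\Psi(x,\theta)$ be real valued and analytic near $(0,\theta_0)\in\R^n\times\R^{n-1}$. Assume that, at this point, $\Psi=0$ and the vectors $\nabla_x\Psi,\partial_{\theta_j}\nabla_x\Psi$ form a basis. Then the conormal bundle of $\{t=\Psi\}$ defines a contact transformation, which is quantized by the operator $\mathcal T$ with kernel $(t-\Psi)_+^5$ \cite[Chapters II and III]{SKK73}. Thus $\mathcal T$ is an isomorphism from germs of microfunctions at $(0,\nabla_x\Psi)$ to germs at $(0,\theta_0;dt-d_\theta\Psi)$. For analytic $a(t,\theta,x)$, the operator with kernel $a\,(t-\Psi)_+^5$ equals $\mathcal TA$, where $A$ is microdifferential of order zero, with principal symbol $a(0,\theta_0,0)$ at $(0,\nabla_x\Psi)$.
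\end{enumerate}
Statement (B3) is usually given for the kernel $\delta(t-\Psi)$, which differs from ours by the elliptic factor $\partial_t^6/120$. These facts give a vector valued form of the support theorem of \cite{BQ87}.

\begin{lemma}\label{lem_support}
Let $f$ be a continuous $\C^J$-valued function near $0\in\R^n$, supported in $\{\eta\cdot x\ge0\}$. For $l=1,\dots,J$, let $\Psi_l,\theta_l$ be as in {\rm(B3)}, with $\nabla_x\Psi_l(0,\theta_l)\in\R_+\eta$ and $\Psi_l(\cdot,\theta_l)>0$ on $\supp f\setminus\{0\}$. Let $a_l$ be analytic row vectors whose values at $(0,\theta_l,0)$ are linearly independent. If
\[
\int(t-\Psi_l(x,\theta))_+^5\,a_l(t,\theta,x)f(x)\,dx=0
\]
for $(t,\theta)$ near $(0,\theta_l)$ and all $l$, then $0\notin\supp f$.
\end{lemma}

\begin{proof}
The germ of the integral at $(0,\theta_l)$ depends only on the germ of $f$ at the origin. By (B3), $\mathcal T_lA_lf=0$, so $A_lf=0$ as a microfunction at $(0,\eta)$. Here $A_l$ is a row of operators with principal symbol $a_l(0,\theta_l,0)$ at that point. The matrix with rows $A_l$ is elliptic there, so $(0,\eta)\notin\WF_A(f)$ by (B2). The conclusion follows from (B1).
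\end{proof}

\begin{thebibliography}{dHILV23}

\bibitem[BB90]{BB90} G. Beylkin and R. Burridge, Linearized inverse scattering problems in acoustics and elasticity, \emph{Wave Motion} 12 (1990).

\bibitem[BK92]{BK92} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), \emph{Comm. Partial Differential Equations} 17 (1992).

\bibitem[BQ87]{BQ87} J. Boman and E. T. Quinto, Support theorems for real-analytic Radon transforms, \emph{Duke Math. J.} 55 (1987).

\bibitem[CLSW98]{CLSW98} F. Clarke, Yu. Ledyaev, R. Stern and P. Wolenski, \emph{Nonsmooth Analysis and Control Theory}, Springer, 1998.

\bibitem[CNO20]{CNO20} C. C\^arstea, G. Nakamura and L. Oksanen, Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain, \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem[dHILV23]{dHILV23} M. de Hoop, J. Ilmavirta, M. Lassas and A. V\'arilly-Alvarado, Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization, preprint, 2023.

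\bibitem[dHNZ19]{dHNZ19} M. de Hoop, G. Nakamura and J. Zhai, Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map, \emph{SIAM J. Appl. Math.} 79 (2019).

\bibitem[dHUV20]{dHUV20} M. de Hoop, G. Uhlmann and A. Vasy, Recovery of material parameters in transversely isotropic media, \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem[DZ19]{DZ19} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.

\bibitem[ER02]{ER02} G. Eskin and J. Ralston, On the inverse boundary value problem for linear isotropic elasticity, \emph{Inverse Problems} 18 (2002).

\bibitem[FM02]{FM02} Y. B. Fu and A. Mielke, A new identity for the surface-impedance matrix and its application to the determination of surface-wave speeds, \emph{Proc. R. Soc. Lond. A} 458 (2002).

\bibitem[FO26]{FO26} S. Filippas and L. Oksanen, Stability for a formally determined Lorentzian inverse problem, arXiv:2610.10413.

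\bibitem[H\"or90]{Hor90} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[Ivr79]{Ivr79} V. Ivrii, Wave fronts of solutions of symmetric pseudodifferential systems, \emph{Siberian Math. J.} 20 (1979).

\bibitem[Lud60]{Lud60} D. Ludwig, Exact and asymptotic solutions of the Cauchy problem, \emph{Comm. Pure Appl. Math.} 13 (1960).

\bibitem[MR07]{MR07} A. Mazzucato and L. Rachele, On uniqueness in the inverse problem for transversely isotropic elastic media with a disjoint wave mode, \emph{Wave Motion} 44 (2007).

\bibitem[NU94]{NU94} G. Nakamura and G. Uhlmann, Global uniqueness for an inverse boundary problem arising in elasticity, \emph{Invent. Math.} 118 (1994); erratum, 152 (2003).

\bibitem[OAI26]{OAI26} OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, 2026, github.com/openai/math.

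\bibitem[ORS26]{ORS26} L. Oksanen, Rakesh and M. Salo, Semiglobal uniqueness for the Lorentzian Calder\'on problem, arXiv:2608.13116.

\bibitem[Rac00]{Rac00} L. Rachele, An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior, \emph{J. Differential Equations} 162 (2000).

\bibitem[Rac03]{Rac03} L. Rachele, Uniqueness of the density in an inverse problem for isotropic elastodynamics, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem[SdH02]{SdH02} C. Stolk and M. de Hoop, Microlocal analysis of seismic inverse scattering in anisotropic elastic media, \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem[SKK73]{SKK73} M. Sato, T. Kawai and M. Kashiwara, Microfunctions and pseudo-differential equations, in \emph{Lecture Notes in Math.} 287, Springer, 1973.

\bibitem[Str62]{Str62} A. N. Stroh, Steady state problems in anisotropic elasticity, \emph{J. Math. and Phys.} 41 (1962).

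\bibitem[SU05]{SU05} P. Stefanov and G. Uhlmann, Boundary rigidity and stability for generic simple metrics, \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem[SUV18]{SUV18} P. Stefanov, G. Uhlmann and A. Vasy, Local recovery of the compressional and shear speeds from the hyperbolic DN map, \emph{Inverse Problems} 34 (2018).

\bibitem[Tat95]{Tat95} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem[Wak84]{Wak84} S. Wakabayashi, Singularities of solutions of the Cauchy problem for symmetric hyperbolic systems, \emph{Comm. Partial Differential Equations} 9 (1984).

\end{thebibliography}

\end{document}
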